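\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,a4wide}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{exmp}[thm]{Example}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bV}{\mathbb{V}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\sO}{\mathscr{O}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}

\begin{document}

\title[Asphericity of the base of a family]{Symplectic asphericity of the base of a family of log canonical stable minimal models}
\author{Claude}
\date{Autonomous unpublished manuscript}

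\begin{abstract}
We add topological conclusions to the hyperbolicity theorem of Shentu and Zhao. A projective manifold which carries a log smooth family of lc stable minimal models with finite classifying map has an ample line bundle of degree zero on $\pi_2$. In particular its fundamental group is large. The boundary may have any coefficients in $[0,1]$, and the fibers may be uniruled. Largeness is also proved for several classes of singular fibers, including klt Calabi--Yau pairs with a simultaneous log resolution. The main tool is a weighted sum of traces over the strata of the boundary. It vanishes on spheres by Gromov--Witten theory and is positive on curves by Hodge theory.
\end{abstract}

\maketitle

\section{Introduction}

A stable minimal model $(X,B),A$, in the sense of Birkar \cite{Bir}, is a projective slc pair $(X,B)$ with $K_X+B$ semi-ample, together with a $\bQ$-divisor $A\geq0$ such that $(X,B+tA)$ is slc and $K_X+B+tA$ is ample for small $t>0$. Those with fixed numerical data $(d,\Phi_c,\Gamma,\sigma)$ have a projective coarse moduli space. Shentu and Zhao \cite{SZ} call a family of lc stable minimal models admissible if it has a log smooth birational model and the coefficients of $B$ are less than $1$. Their main theorem gives five properties of the base. These are the big Picard theorem, Borel hyperbolicity and Brody hyperbolicity when the classifying map is quasi-finite, and Viehweg and pseudo Kobayashi hyperbolicity when it is generically finite.

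These properties do not force the fundamental group to be infinite. A projective manifold with ample cotangent bundle has all five, and it can be simply connected \cite{BD}. We prove further properties of the base, which exclude such manifolds.

Fix a small rational $a>0$. A \emph{log smooth model} of a family $(X^o,B^o),A^o\to S^o$ is a fiberwise birational log smooth family $(Y,\Theta)\to S^o$ to which the log pluricanonical forms of $(X^o,B^o+aA^o)$ pull back. See Definition \ref{defn_model} for this and the related terms.

\begin{thm}\label{thm_main}
Let $f^o:(X^o,B^o),A^o\to S^o$ be a family of $(d,\Phi_c,\Gamma,\sigma)$-lc stable minimal models over a smooth quasi-projective variety of positive dimension, with classifying map $\xi^o:S^o\to M_{\rm lc}(d,\Phi_c,\Gamma,\sigma)$. Assume one of the following.
\begin{enumerate}
\item[(A)] The family $(X^o,A^o+B^o)\to S^o$ is log smooth. Coefficient $1$ is allowed in $B^o$.
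\item[(B)] There is a crepant log smooth model with coefficients in $[0,1)$.
\item[(C)] There is a log smooth model whose fibers have positive geometric genus.
\item[(D)] There is a simultaneous log resolution, and every $(X_s,B_s)$ is klt with $K_{X_s}+B_s\sim_{\bQ}0$.
\end{enumerate}
Then the following hold.
\begin{itemize}
\item\emph{(isotriviality)} Let $Z\to S^o$ be a morphism from a normal projective variety. If $\pi_1(Z)$ has finite image in $\pi_1(S^o)$, then $\xi^o$ is constant on $Z$.
\item\emph{(large fundamental group)} If $\xi^o$ is quasi-finite, then the universal cover of $S^o$ has no compact analytic subset of positive dimension.
\end{itemize}
If $S^o$ is projective and \emph{(A)} or \emph{(B)} holds, then one also has the following.
\begin{itemize}
\item\emph{(symplectic asphericity)} If $\xi^o$ is finite, then some ample line bundle on $S^o$ has degree zero on $\pi_2(S^o)$. Hence $H^{2k}(\pi_1(S^o),\bQ)\neq0$ for $0\leq k\leq\dim S^o$.
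\item\emph{(effective Viehweg hyperbolicity)} If $\xi^o$ is generically finite, then $S^o$ is of general type, $h^0(mK_{S^o})\geq1$ for $m\geq2$, and $h^0(mK_{S^o})\geq2$ for $m\geq4$.
\end{itemize}
\end{thm}

Some condition on degenerations is needed, since a Lefschetz pencil has a simply connected base. In fact a family over such a base must degenerate in codimension one, whatever the Kodaira dimension of the base.

\begin{cor}\label{cor_divisor}
Let $S$ be a projective manifold with finite fundamental group. If a Zariski open subset $S^o\subset S$ carries a family as in Theorem \ref{thm_main} with $\xi^o$ non-constant, then $S\setminus S^o$ contains a divisor.
\end{cor}

\begin{exmp}[Pairs of log general type]
Let $(Y,\Theta)\to S^o$ be a log smooth family of klt pairs with $K_{Y_s}+\Theta_s$ nef and big. Its relative lc model satisfies (B). Nothing is asked of $K_{Y_s}$ itself. If $p_g(Y_s)>0$, then (C) applies and nefness can be dropped.
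\end{exmp}

\begin{exmp}[Calabi--Yau and Fano pairs]
Case (D) puts no restriction on the singularities of $A_s$, and allows all klt singularities of $(X_s,B_s)$. It applies to a stable Fano pair $(X,B),A$ through the Calabi--Yau pair $(X,A+B),A$, provided the latter is klt.
\end{exmp}

One expects more than Theorem \ref{thm_main}: for every admissible family with $\xi^o$ quasi-finite, every subvariety of positive dimension should have a $\pi_1$-image of exponential growth. We do not prove this. Our argument treats complete subvarieties in the cases (A)--(D), and gives no growth estimate. Remark \ref{rmk_limits} explains where it stops.

The \emph{five hyperbolicity properties} rest on the Higgs sheaves of Viehweg--Zuo \cite{VZ} and on the work of Campana--P\u{a}un \cite{CP}, Popa--Schnell \cite{PS}, Deng \cite{Deng}, Deng--Lu--Sun--Zuo \cite{DLSZ} and Wei--Wu \cite{WW}. After \cite{SZ}, Shentu \cite{Sh1,Sh2} treated slc fibers, and Casalaina-Martin--Zhjeqi \cite{CZ} treated bases which are stacks.

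The \emph{fundamental group} of moduli spaces was studied from this point of view by L\"u--Sun--Zuo \cite{LSZ}, who call the growth condition above topological hyperbolicity. They obtained results when a Torelli theorem is available, and for elliptic surfaces. Theorem \ref{thm_main} uses no Torelli theorem.

The \emph{symplectic input} is the invertibility of Seidel's operator \cite{Sei,LMP,McD}. McDuff \cite{McD,McD2} used it to split the cohomology ring of a Hamiltonian fibration over the sphere and to control its characteristic numbers, under assumptions on the Gromov--Witten invariants or the cohomology of the fiber. The strata of a boundary divisor can be arbitrary projective manifolds, so we need an identity which holds for every fiber (Proposition \ref{prop_K}). Summing it over the strata with suitable weights leads to our main technical result.

\begin{thm}[=Theorem \ref{thm_class}]
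Let $g:(Y,\Theta)\to S$ be a log smooth family of relative dimension $d$, with coefficients in $[0,1)$, over a smooth quasi-projective variety. Suppose that $L=K_{Y/S}+\Theta$ is nef on $Y_C$ for every curve $C\to S$. Then there are $V>0$, a class $\eta\in H^2(S,\bQ)$, and classes $\tau_\delta\in H^2(S,\bQ)$ for rational $0<\delta\leq1$, such that $\tau_\delta$ vanishes on $\pi_2(S)$ and
$$\tau_\delta\cdot C\geq V^{-1}(L^{d+1}\cdot Y_C)-\delta\,\eta\cdot C$$
for every curve $C\to S$. If $S$ is projective, then $\eta$ and $\tau_\delta$ are classes of $\bQ$-divisors.
\end{thm}

In \S\ref{sec_trace} we define the trace of a divisor class in a smooth family and prove its positivity. In \S\ref{sec_sphere} we compute traces over spheres. The classes $\tau_\delta$ are constructed in \S\ref{sec_models}, and Theorem \ref{thm_main} is proved in \S\ref{sec_proof}.

{\bf Notations:}
\begin{itemize}
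\item Varieties are defined over $\bC$. Cohomology has rational coefficients unless others are shown. The oriented two-sphere is $\bS^2$.
\item A \emph{curve} $C\to S$ is a morphism from a smooth connected projective curve. Base change to $C$ is indicated by a subscript, and $F$ is the class of a fiber over $C$.
\item A \emph{log smooth family} $(Y,\Theta)\to S$ is a smooth projective morphism with connected fibers, with a $\bQ$-divisor $\Theta=\sum b_iD_i$ such that $\sum D_i$ has simple normal crossings and every $D_I=\bigcap_{i\in I}D_i$ is smooth over $S$. We put $D_\emptyset=Y$.
\item Traces on graded spaces are ordinary traces. No sign is attached to odd degrees.
\end{itemize}

\section{Traces in a smooth projective family}\label{sec_trace}

Let $p:Z\to S$ be a smooth projective morphism of pure relative dimension $e$ over a smooth quasi-projective variety. Its fibers may be disconnected. Put $R^i=R^ip_*\bQ$ and $\End^kR=\bigoplus_i{\rm Hom}(R^i,R^{i+k})$.

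\subsection{Adapted splittings}

A \emph{splitting} is an isomorphism $Rp_*\bQ\simeq\bigoplus_iR^i[-i]$ which is the identity on cohomology sheaves. Splittings exist by \cite{Del68}. In a splitting, cup product with $x\in H^2(Z)$ has components
$$x_r\in H^r(S,\End^{2-r}R),\qquad r\geq0.$$
Here $x_0$ is cup product on the fibers, and $\tr x_2\in H^2(S)$. These data pull back under continuous maps to $S$. The next lemma is a weak form of the normalization in \cite{Del94}.

\begin{lem}\label{lem_split}
Let $\ell$ be the class of a $p$-ample $\bQ$-divisor. There is a splitting with $\ell_1=0$. If $S$ is projective, it can be chosen so that $\tr\ell_2$ is the class of a $\bQ$-divisor.
\end{lem}
\begin{proof}
We work in the derived category of mixed Hodge modules \cite{Sai}. There a splitting exists by the decomposition theorem, and $\ell$ is a morphism $Rp_*\bQ\to Rp_*\bQ(1)[2]$. Changing the splitting by $1+v$, with $v\in\Ext^1(\bQ,\End^{-1}R)$, replaces $\ell_1$ by $\ell_1+[\ell_0,v]$. By hard Lefschetz and the representation theory of $\mathfrak{sl}_2$, the map
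$$[\ell_0,-]:\End^{-1}R\to\End^1R\,(1)$$
is an isomorphism of variations of Hodge structure. So we can arrange $\ell_1=0$. The class $\tr\ell_2$ then comes from $\Ext^2(\bQ,\bQ(1))$. For projective $S$ it is therefore a rational class of type $(1,1)$.
\end{proof}

We fix such a splitting for each $\ell$ and write $\tau_Z(\ell)=\tr\ell_2\in H^2(S)$.

\subsection{Positivity over a curve}

The next result is a Hodge index inequality, of the kind used for height pairings over function fields \cite{Bei}. We need Hodge theory with coefficients in a polarized variation of Hodge structure on a projective manifold. The cohomology groups carry functorial pure Hodge structures, and the Hodge--Riemann relations hold on their primitive parts. This is due to Deligne; see \cite[\S2]{Zuc}.

\begin{prop}\label{prop_positive}
Let $C\to S$ be a curve such that $Z_C\neq\emptyset$ and $\ell$ is ample on $Z_C$. Then $\tau_Z(\ell)\cdot C>0$. If the fibers are connected, then
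$$\tau_Z(\ell)\cdot C\geq\frac{\ell^{e+1}\cdot Z_C}{\ell^e\cdot F}.$$
\end{prop}
\begin{proof}
Pull everything back to $C$, so that $\ell=\ell_0+\ell_2$. For $0\leq j\leq e$ let $P^j\subset R^j$ be the primitive part, and put $k=e-j$. The Lefschetz decomposition gives projections ${\rm pr}:R^{j+2t}\to\ell_0^tP^j$. Set
$$h_j(\ell)=\sum_{t=0}^k\int_C\tr\bigl({\rm pr}\circ\ell_2|_{\ell_0^tP^j}\bigr).$$
Then $\tau_Z(\ell)\cdot C=\sum_jh_j(\ell)$. Fix $j$ with $P^j\neq0$. We show that $h_j(\ell)>0$.

\emph{Step 1: A primitive Hodge class.} Let $\bV=(P^j)^\vee$, and let $Q$ be the form on $\bV$ dual to $(x,y)\mapsto\int_F\ell_0^kxy$. Up to sign, $Q$ is a polarization. The splitting gives
$$H^j(Z_C,p^*\bV)=\bigoplus_{r=0}^2H^r(C,R^{j-r}\otimes\bV).$$
In every degree the Leray filtration $\mathcal L^\bullet$ consists of Hodge substructures. Indeed, $\mathcal L^1$ is the kernel of restriction to a fiber, and $\mathcal L^2$ is the image of the Gysin map from a fiber. Hence
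$$W=\{y\in H^j(Z_C,p^*\bV)\mid\ell^{k+1}y\in\mathcal L^2,\ \ell^{k+2}y=0\}$$
is a Hodge substructure. Its elements are primitive, since $\dim Z_C=e+1$.

Write $y=y_0+y_1+y_2$. The first condition says that $\ell_0^{k+1}y_0=0$ and $\ell_0^{k+1}y_1=0$. By hard Lefschetz this means $y_0\in H^0(C,P^j\otimes\bV)$ and $y_1=0$. Since $\ell_0^{k+2}:R^{j-2}\to R^{j+2k+2}$ is an isomorphism, the second condition then holds for exactly one $y_2$. Thus restriction to the fibers identifies $W$ with $H^0(C,P^j\otimes\bV)$. Let $y\in W$ correspond to the identity of $P^j$. It is a non-zero rational primitive class of type $(0,0)$. The Hodge--Riemann relations give
\begin{equation}\label{eq_HR}
\int_{Z_C}Q(y,\ell^{k+1}y)\neq0.
\end{equation}

\emph{Step 2: Computing the integral.} We have
$$\ell^{k+1}y=\sum_{t=0}^k\ell_0^{k-t}\ell_2\ell_0^t\,y_0+\ell_0^{k+1}y_2\in\mathcal L^2.$$
The pairing of this class with $y$ only involves the component $y_0$ of $y$. The last term pairs to zero with $y_0$, because $y_0$ is primitive on the fibers. For $x\in P^j$ and $w\in R^{j+2t}$, the integral $\int_Fx\,\ell_0^{k-t}w$ depends only on ${\rm pr}(w)$. Since $y_0$ is the identity tensor, the integral in (\ref{eq_HR}) equals $\pm h_j(\ell)$. So $h_j(\ell)\neq0$.

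\emph{Step 3: The sign.} For rational $N\geq0$, the class $\ell+NF$ is ample, and its component $(\ell+NF)_1$ vanishes in the same splitting. Steps 1 and 2 show that
$$h_j(\ell+NF)=h_j(\ell)+N(k+1)\,{\rm rank}\,P^j$$
is never zero. As $h_j(\ell)$ is rational, it is positive.

Finally, if the fibers are connected and $j=0$, then $y=1$, and Step 2 gives $h_0(\ell)=(\ell^{e+1}\cdot Z_C)/(\ell^e\cdot F)$.
\end{proof}

\section{Traces over the two-sphere}\label{sec_sphere}

\subsection{Setting}\label{sec_setting}

Let $p:Z\to S$ be as in \S\ref{sec_trace} and let $u:\bS^2\to S$ be a $C^\infty$ map. Let $P\to\bS^2$ be the pullback bundle, $M$ a fiber, and $\eps\in H^2(P)$ the class of a fiber. Classes on $Z$ and their pullbacks to $P$ are denoted by the same symbols. Put $\kappa=K_{Z/S}$.

A splitting identifies $H^*(P)$ with the free module $H\oplus\eps H$ over $\bQ[\eps]/(\eps^2)$, where $H=H^*(M)$. A class $x\in H^2(P)$ acts as $x_0+\eps x_2$. Its trace over this ring is $\eps\,t_P(x)$, where $t_P(x)=\tr x_2$. So $t_P$ is linear and does not depend on the splitting. For $p$-ample $\ell$ we have
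\begin{equation}\label{eq_compare}
\tau_Z(\ell)\cdot u_*[\bS^2]=t_P(\ell).
\end{equation}

Assume now that $M$ is connected. The pullback of a K\"ahler form on $Z$, plus a large multiple of the area form of $\bS^2$, is a symplectic form $\Omega$ on $P$. Thus $P$ is a Hamiltonian fibration, with vertical first Chern class $-\kappa$. Let $\Lambda$ be the ring of series $\sum c_i(q)T^{\lambda_i}$ with $c_i\in\bQ[q^{\pm1}]$ and real $\lambda_i\to\infty$. For $\beta\in H_2(P,\bZ)$ put $z^\beta=q^{\kappa\cdot\beta}T^{\Omega\cdot\beta}$.

We use the genus zero Gromov--Witten invariants $\langle\cdots\rangle_\beta$ of the closed symplectic manifold $P$, with the divisor axiom and the associativity of the quantum product \cite{FO,McD}. They vanish if $\eps\cdot\beta<0$, because the projection to $\bS^2$ is holomorphic for some tame almost complex structure. They also vanish if $\beta\neq0$ and $\Omega\cdot\beta\leq0$. Poincar\'e pairings are written $(\ ,\ )$.

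\begin{thm}[Seidel, Lalonde--McDuff--Polterovich, McDuff]\label{thm_Seidel}
Define an endomorphism $\Psi$ of $H\otimes\Lambda$ by
$$(\Psi x,x')=\sum_{\eps\cdot\beta=1}\langle\eps x,\eps x'\rangle_\beta\,z^\beta.$$
Then $\Psi$ is quantum multiplication on $M$ by an invertible even class. Its term of class $\beta$ raises cohomological degree by $2\kappa\cdot\beta$.
\end{thm}

See \cite[\S1.1, Theorem 1.5 and \S2.1]{McD}, where $M$ is an arbitrary closed symplectic manifold.

\subsection{The trace of the canonical class}

\begin{prop}\label{prop_K}
One has $t_P(\kappa)=0$.
\end{prop}
\begin{proof}
Traces add over connected components, so we may assume that $M$ is connected. For $y\in H^2(P)$ and $k\geq0$, define an endomorphism $U_k(y)$ of $H^*(P)\otimes\Lambda$ by
$$(U_k(y)x,x')=\sum_{\eps\cdot\beta=k}\langle y,x,x'\rangle_\beta\,z^\beta.$$
Let $\partial=q\,\partial/\partial q$. By the divisor axiom, $U_0(\eps)$ is cup product with $\eps$, and $U_1(\kappa)=\partial U_1(\eps)$. Quantum multiplication by $\eps$ commutes with quantum multiplication by $\kappa$. The terms of this relation with $\eps\cdot\beta=0$ and $\eps\cdot\beta=1$ are
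\begin{equation}\label{eq_comm}
[\eps,U_0(\kappa)]=0,\qquad[U_1(\eps),U_0(\kappa)]=[\partial U_1(\eps),\eps].
\end{equation}
By the first equation, the block matrices on $H\oplus\eps H$ have the form
$$\eps=\begin{pmatrix}0&0\\1&0\end{pmatrix},\qquad
U_0(\kappa)=\begin{pmatrix}G&0\\G'&G\end{pmatrix},\qquad
U_1(\eps)=\begin{pmatrix}E&\Psi\\ \ast&\ast\end{pmatrix}.$$
The top row of the second equation reads
$$\Psi G=G\Psi,\qquad\Psi G'+EG-GE=\partial\Psi.$$
Let $\mu$ act on $H^i(M)$ as $i/2$. Theorem \ref{thm_Seidel} shows that $\Psi$ is invertible and that $\partial\Psi=[\mu,\Psi]$. Therefore
\begin{equation}\label{eq_key}
G'=(\Psi^{-1}\mu\Psi-\mu)+[G,\Psi^{-1}E].
\end{equation}
Hence $\tr G'=0$. The coefficient of $T^0$ in $U_0(\kappa)$ is cup product with $\kappa$, so the coefficient of $T^0$ in $\tr G'$ is $t_P(\kappa)$.
\end{proof}

For fibrations defined by circle actions, (\ref{eq_comm}) is a first order form of the compatibility between shift operators and the quantum connection; see \cite{Iri}.

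\subsection{The trace of the log canonical class}

Let $g:(Y,\Theta)\to S$ be a log smooth family with $\Theta=\sum b_iD_i$. Let $P_I\to\bS^2$ be the pullback of $D_I$ by $u$, and write $t_I=t_{P_I}$. If all $b_i<1$, put
$$w_I=\prod_{i\in I}\frac{b_i}{1-b_i},\qquad w_\emptyset=1.$$
These are the weights in Batyrev's stringy Euler number \cite{Bat}. When $b_i=1-1/m_i$, they count the twisted sectors of the associated root stack.

\begin{prop}\label{prop_log}
If all $b_i<1$, then $\sum_Iw_I\,t_I(K_{Y/S}+\Theta)=0$.
\end{prop}
\begin{proof}
Let $j\notin I$, and let $\iota:P_{I\cup j}\to P_I$ be the inclusion. The maps $\iota^*$ and $\iota_*$ are linear maps between free $\bQ[\eps]/(\eps^2)$-modules. Both $\iota_*\iota^*$ and $\iota^*\iota_*$ are cup product with $D_j$. Their traces agree, so
\begin{equation}\label{eq_cyclic}
t_I(D_j)=t_{I\cup j}(D_j).
\end{equation}
By adjunction,
$$(K_{Y/S}+\Theta)|_{D_I}=K_{D_I/S}+\sum_{j\notin I}b_jD_j|_{D_I}-\sum_{j\in I}(1-b_j)D_j|_{D_I}.$$
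Proposition \ref{prop_K}, applied to $D_I\to S$, gives $t_I(K_{D_I/S})=0$. By (\ref{eq_cyclic}), the sum in the statement equals
$$\sum_j\sum_{I\not\ni j}\bigl(b_jw_I-(1-b_j)w_{I\cup j}\bigr)\,t_I(D_j).$$
Every coefficient in this sum is zero.
\end{proof}

\subsection{Holomorphic forms of top degree}

We keep $g:(Y,\Theta)\to S$, now with arbitrary coefficients, and let $d\geq1$ be its relative dimension. Take $Z=Y$ in \S\ref{sec_setting}.

\begin{prop}\label{prop_form}
Let $0\neq\alpha\in H^{d,0}(M)$, and let $\tilde\alpha\in H^d(P,\bC)$ be its lift given by a splitting. Then
$$\int_P(K_{Y/S}+\Theta)\,\tilde\alpha\,\overline{\tilde\alpha}=0.$$
\end{prop}
\begin{proof}
Let $J\subset H^*(M,\bC)$ be the graded ideal of classes which restrict to zero on every proper closed algebraic subset $W\subset M$. It contains $\alpha$ and $\bar\alpha$, because the $d$-th step of the Hodge filtration on $H^d(W,\bC)$ is zero \cite[8.2.4]{Del74}. In particular $\tilde\alpha|_{P_{\{j\}}}$ is divisible by $\eps$. Hence $\int_PD_j\,\tilde\alpha\,\overline{\tilde\alpha}=0$ for every $j$, and it remains to treat $\kappa$.

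Since $p_g(M)>0$, the manifold $M$ is not uniruled. So the genus zero stable maps in a fixed non-zero class have their images in a proper closed algebraic subset. Their Gromov--Witten invariants with an insertion from $J$ therefore vanish. Thus the quantum product of any class with an element of $J$ is the cup product.

We now use (\ref{eq_key}). The operator $G$ is quantum multiplication by $K_M$ \cite[Proposition 1.6]{McD}, and it is self-adjoint. For reasons of Hodge type, $G\alpha=K_M\cup\alpha=0$, and likewise $G\bar\alpha=0$. Hence $([G,\Psi^{-1}E]\alpha,\bar\alpha)=0$.

On $J\otimes\Lambda$, the operators $\Psi$ and $\Psi^{-1}$ are cup products with two classes. The components of these classes in $H^0(M)\otimes\Lambda$ are inverse to each other. So $(\Psi^{-1}\mu\Psi-\mu)\alpha$ lies in degrees greater than $d$, and it pairs to zero with $\bar\alpha$.

It follows that $(G'\alpha,\bar\alpha)=0$. The coefficient of $T^0$ in this series is $\int_P\kappa\,\tilde\alpha\,\overline{\tilde\alpha}$.
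\end{proof}

\section{Log smooth models of families of stable minimal models}\label{sec_models}

\subsection{The associated stable family}\label{sec_stable}

Let $f:(X,B),A\to S$ be a family of $(d,\Phi_c,\Gamma,\sigma)$-lc stable minimal models over a smooth quasi-projective variety; see \cite{Bir} or \cite[\S4.1]{SZ}. The fibers have dimension $d$, and the coefficients of $A_s$ and $B_s$ lie in $c\bZ^{\geq0}$. For a small rational $a>0$ put $\Delta=B+aA$. Then $(X,\Delta)\to S$ is a stable family of lc pairs. In particular $K_{X/S}+\Delta$ is $\bQ$-Cartier and $f$-ample.

A divisor $\Delta_s$ can be written as $B_s+aA_s$ in only finitely many ways. So the family of pairs and the family of stable minimal models have the same variation over every subvariety of $S$.

We use the following theorem of Fujino, Kov\'acs--Patakfalvi and Patakfalvi--Xu; see \cite{Fuj}, \cite{KP} and \cite[\S2]{PX}.

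\begin{thm}\label{thm_CM}
Let $f:(X,\Delta)\to T$ be a stable family of $d$-dimensional lc pairs over a projective manifold. Then $K_{X/T}+\Delta$ is nef. If the family has maximal variation, then $K_{X/T}+\Delta$ is big, and the divisor class $f_*\bigl((K_{X/T}+\Delta)^{d+1}\bigr)$ is nef and big.
\end{thm}

\subsection{Log smooth models}

\begin{defn}\label{defn_model}
A \emph{log smooth model} of $f$ consists of a log smooth family $g:(Y,\Theta)\to S$ with coefficients in $[0,1]$ and a birational map $\varphi:Y\dashrightarrow X$ over $S$, subject to two conditions.
\begin{enumerate}
\item The map $\varphi$ is an open immersion on an open set which meets every fiber.
\item For every $s\in S$ and every sufficiently divisible $m$, pullback by $\varphi_s$ sends sections of $m(K_{X_s}+\Delta_s)$ to sections of $m(K_{Y_s}+\Theta_s)$.
\end{enumerate}
The model is \emph{crepant} if $\varphi$ is a morphism and $K_{Y/S}+\Theta=\varphi^*(K_{X/S}+\Delta)$. It is a \emph{simultaneous log resolution} if $\varphi$ is a morphism and $\Theta$ is the reduced sum of the exceptional divisors and the strict transform of ${\rm supp}\,\Delta$.
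\end{defn}

In these two special cases (2) is automatic, since the fibers are lc. Condition (2) is not written in the definition of admissibility in \cite{SZ}, but the corresponding comparison of direct images is used in the construction of the Higgs sheaves there.

\begin{lem}\label{lem_big}
Let $(Y,\Theta)$ be a log smooth model of $f$, and let $C\to S$ be a curve on which the classifying map is not constant. Then $K_{Y_C/C}+\Theta_C$ is big.
\end{lem}
\begin{proof}
A section of $m(K_{X_C/C}+\Delta_C)$ pulls back to a rational section of $m(K_{Y_C/C}+\Theta_C)$. The pullback has no vertical poles by (1) and no horizontal poles by (2). The divisor $K_{X_C/C}+\Delta_C$ is big by Theorem \ref{thm_CM}, and the lemma follows.
\end{proof}

\subsection{Aspherical classes associated with a log smooth family}

\begin{thm}\label{thm_class}
Let $g:(Y,\Theta)\to S$ be a log smooth family of relative dimension $d$, with coefficients in $[0,1)$, over a smooth quasi-projective variety. Suppose that $L=K_{Y/S}+\Theta$ is nef on $Y_C$ for every curve $C\to S$. Then there are $V>0$, a class $\eta\in H^2(S,\bQ)$, and classes $\tau_\delta\in H^2(S,\bQ)$ for rational $0<\delta\leq1$, such that $\tau_\delta$ vanishes on $\pi_2(S)$ and
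\begin{equation}\label{eq_main}
\tau_\delta\cdot C\geq V^{-1}(L^{d+1}\cdot Y_C)-\delta\,\eta\cdot C
\end{equation}
for every curve $C\to S$. If $S$ is projective, then $\eta$ and $\tau_\delta$ are classes of $\bQ$-divisors.
\end{thm}
\begin{proof}
Choose an ample divisor $h$ on $Y$ and put $\ell=L+\delta h$. The hypothesis for constant curves says that $L$ is nef on the fibers, so $\ell$ is $g$-ample. Define
$$V=(L+h)^d\cdot Y_s,\qquad\eta=\sum_Iw_I\,\tau_{D_I}(h),\qquad\tau_\delta=\sum_Iw_I\,\tau_{D_I}(\ell)-\delta\eta.$$
For projective $S$, these are divisor classes by Lemma \ref{lem_split}.

Let $u:\bS^2\to S$ be a $C^\infty$ map. By (\ref{eq_compare}), the linearity of $t_I$, and Proposition \ref{prop_log},
$$\tau_\delta\cdot u_*[\bS^2]=\sum_Iw_I\,t_I(L)=0.$$

Both sides of (\ref{eq_main}) vanish if $C\to S$ is constant. Otherwise $Y_C\to Y$ is finite, so $\ell$ is ample on $Y_C$ and on each of its strata. The weights $w_I$ are non-negative, and $w_\emptyset=1$. Proposition \ref{prop_positive} gives
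$$(\tau_\delta+\delta\eta)\cdot C\geq\tau_Y(\ell)\cdot C\geq\frac{\ell^{d+1}\cdot Y_C}{\ell^d\cdot F}\geq\frac{L^{d+1}\cdot Y_C}{V}.\qedhere$$
\end{proof}

\section{Topological properties of the base}\label{sec_proof}

Throughout this section we write $S=S^o$ and $\xi=\xi^o$.

\subsection{Curves with finite image in the fundamental group}\label{sec_curves}

Let $v:C\to S$ be a curve such that $\pi_1(C)$ has finite image in $\pi_1(S)$. After a finite \'etale cover of $C$, the image is trivial. Then $v$ is null-homotopic on the $1$-skeleton of $C$. Hence $v$ is homotopic, relative to a base point, to a composition
\begin{equation}\label{eq_collapse}
C\xrightarrow{\ \gamma\ }\bS^2\xrightarrow{\ u\ }S
\end{equation}
with $\deg\gamma=1$ and $u$ of class $C^\infty$. In particular, a class in $H^2(S)$ which vanishes on $\pi_2(S)$ has degree zero on $C$.

\begin{prop}\label{prop_notbig}
Let $g:(Y,\Theta)\to S$ be a log smooth family of relative dimension $d\geq1$ whose fibers have positive geometric genus. Let $C\to S$ be a curve with finite image on $\pi_1$. Then $K_{Y_C/C}+\Theta_C$ is not big.
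\end{prop}
\begin{proof}
We may assume (\ref{eq_collapse}). Let $P=u^*Y$, and let $M$ be the fiber over the base point. The covering homotopy theorem gives a bundle map $\hat\gamma:Y_C\to P$ over $\gamma$. It has degree one, is the identity on $M$, and respects the classes pulled back from $Y$. Choose $0\neq\alpha\in H^{d,0}(M)$, and put $\theta=\hat\gamma^*\tilde\alpha$ and $L=K_{Y_C/C}+\Theta_C$. By Proposition \ref{prop_form},
$$\int_{Y_C}L\,\theta\,\bar\theta=0.$$

We now replace $\theta$ by a holomorphic form. Let $h$ be an ample class on $Y$, and consider the Hodge substructure
$$W=\{y\in H^d(Y_C)\mid hy\in F\cdot H^d(Y_C)\}.$$
Since $h\alpha=0$ on $M$, the class $h\tilde\alpha$ is divisible by $\eps$. So $\theta\in W_{\bC}$. The $(d,0)$-component $\theta'$ of $\theta$ also lies in $W_{\bC}$, and it also restricts to $\alpha$ on $M$.

The monodromy over $C$ is trivial, so $\theta-\theta'$ defines an element of $H^1(C)\otimes H^{d-1}(M,\bC)$. This element is killed by $h$, and hence vanishes by hard Lefschetz. Thus $\theta-\theta'$ is divisible by $F$. As $L\alpha=L\bar\alpha=0$ on $M$, we obtain $\int_{Y_C}L\,\theta'\,\bar\theta'=0$.

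The class $\theta'$ is a non-zero holomorphic $d$-form on the $(d+1)$-fold $Y_C$. So $(\sqrt{-1})^{d^2}\theta'\wedge\bar\theta'$ pairs positively with ample divisors and non-negatively with effective divisors. By Kodaira's lemma, $L$ is not big.
\end{proof}

\subsection{Isotriviality and the large fundamental group}

\begin{thm}\label{thm_curve}
Under the assumptions of Theorem \ref{thm_main}, let $C\to S$ be a curve with finite image on $\pi_1$. Then $\xi$ is constant on $C$.
\end{thm}
\begin{proof}
\emph{Case (B).} By Theorem \ref{thm_CM}, the crepant model satisfies the hypothesis of Theorem \ref{thm_class}. By \S\ref{sec_curves}, $\tau_\delta\cdot C=0$ for every $\delta$. Letting $\delta\to0$ in (\ref{eq_main}) gives
$$(K_{X_C/C}+\Delta_C)^{d+1}=L^{d+1}\cdot Y_C\leq0.$$
So $\xi$ is constant on $C$, again by Theorem \ref{thm_CM}.

\emph{Case (A).} Take a rational $t<1$ so close to $1$ that $K_{X/S}+t\Delta$ is $f$-ample. Then $(X,t\Delta)\to S$ is a log smooth stable family with coefficients in $[0,1)$. It has the same variation as $(X,\Delta)$ over every subvariety. The argument of case (B) applies to it, with $(Y,\Theta)=(X,t\Delta)$.

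\emph{Case (C).} Combine Lemma \ref{lem_big} and Proposition \ref{prop_notbig}.

\emph{Case (D).} Let $g:(Y,\Theta)\to S$ be the simultaneous log resolution, and suppose that $\xi$ is not constant on $C$. Then $K_{Y_C/C}+\Theta_C$ is big by Lemma \ref{lem_big}. Write $K_{Y/S}+B_Y=\varphi^*(K_{X/S}+B)$. The divisor $B_Y$ is supported on $\Theta$, and its coefficients are less than $1$. By the seesaw theorem, $m(K_{Y/S}+B_Y)\sim g^*N$ for some $m>0$ with $mB_Y$ integral and some line bundle $N$ on $S$.

We first make $N$ an $m$-th power. Let $S'$ be the complement of the zero section in the line bundle $N\boxtimes\sO(-m,m)$ over $S\times\bP^1\times\bP^1$. On $S'$ we have $N\simeq N_1^{\otimes m}$, where $N_1=\sO(1,-1)$. The fiber of $S'\to S$ has fundamental group $\bZ/m$, so $\pi_1(S')\to\pi_1(S)$ has finite kernel.

After a finite cover of $C$, the bundle $N|_C$ has an $m$-th root. This root is a difference of two base point free line bundles, and each of these is the pullback of $\sO(1)$ by a map to $\bP^1$. So $C$ lifts to $S'$, still with finite image on $\pi_1$. We replace $S$ by $S'$.

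Now $(K_{Y/S}\otimes g^*N_1^{-1})^{\otimes m}$ has a rational section with divisor $-mB_Y$. Take the normalized cover of $Y$ obtained by extracting its $m$-th root. The cover is \'etale outside $\Theta$, and \'etale locally it is the product of $S$ with a toric variety. A functorial log resolution commutes with smooth morphisms \cite{Wlo}. It therefore gives a pair $(\hat Y,\hat\Theta)$ which is log smooth over $S$, where $\hat\Theta$ is the reduced preimage of $\Theta$. Taking a component and its Stein factorization replaces $S$ and $C$ by finite \'etale covers. So we may assume that $\hat Y$ has connected fibers.

On each fiber the root is a non-zero rational $d$-form. It is square integrable, since the coefficients of $B_Y$ are less than $1$. Hence it is holomorphic, and $p_g(\hat Y_s)>0$. By the logarithmic ramification formula, $K_{\hat Y_C/C}+\hat\Theta_C$ is big. This contradicts Proposition \ref{prop_notbig}.
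\end{proof}

Any two points of a projective variety lie on the image of a curve. So Theorem \ref{thm_curve} gives the first assertion of Theorem \ref{thm_main}.

For the second, suppose that the universal cover of $S$ contains a compact irreducible analytic subset of positive dimension. Its normalization $Z$ is finite over a projective subvariety of $S$, and hence is projective. The map $\pi_1(Z)\to\pi_1(S)$ is trivial. So $\xi$ is constant on $Z$, and $\xi$ is not quasi-finite.

\begin{proof}[Proof of Corollary \ref{cor_divisor}]
In the notation of the corollary, suppose that $S\setminus S^o$ has codimension at least two. Then $\pi_1(S^o)=\pi_1(S)$ is finite. Any two points of $S^o$ lie on a complete intersection curve which avoids $S\setminus S^o$. So $\xi^o$ is constant by Theorem \ref{thm_curve}.
\end{proof}

\subsection{Symplectic asphericity}

\begin{thm}
Assume that $S$ is projective, that $\xi$ is finite, and that \emph{(A)} or \emph{(B)} holds. Then an ample class on $S$ vanishes on $\pi_2(S)$, and $H^{2k}(\pi_1(S),\bQ)\neq0$ for $0\leq k\leq\dim S$.
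\end{thm}
\begin{proof}
Take $(Y,\Theta)$ as in the proof of Theorem \ref{thm_curve}, and put $\lambda=g_*(L^{d+1})$. By Theorem \ref{thm_CM}, $\lambda$ is nef and big on a resolution of each subvariety of $S$. So $\lambda$ is ample by the Nakai--Moishezon criterion, and $V^{-1}\lambda-\delta\eta$ is ample for small $\delta$. By (\ref{eq_main}), the divisor class $\tau_\delta-(V^{-1}\lambda-\delta\eta)$ is nef. Therefore $\tau_\delta$ is ample.

Since $\tau_\delta$ vanishes on $\pi_2(S)$, Hopf's exact sequence shows that it is the pullback of a class in $H^2(\pi_1(S),\bQ)$. The $k$-th power of that class is non-zero for $k\leq\dim S$, because $\tau_\delta^k\neq0$.
\end{proof}

\subsection{Effective Viehweg hyperbolicity}

Assume that $S$ is projective, that $\xi$ is generically finite, and that (A) or (B) holds. The family $(Y,\Theta)$ is a log smooth family of klt pairs of log general type with maximal variation. So $S$ is of general type by the theorem of Wei--Wu \cite{WW}.

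The map $\xi$ contracts no subvariety of positive dimension through a general point of $S$. By the first assertion of Theorem \ref{thm_main}, the normalization of such a subvariety has infinite $\pi_1$-image in $S$. In other words, $S$ has generically large fundamental group.

Koll\'ar \cite[Theorem 16.3]{Kol} proved that a projective manifold of general type with generically large fundamental group has $h^0(mK)\geq1$ for $m\geq2$ and $h^0(mK)\geq2$ for $m\geq4$. This completes the proof of Theorem \ref{thm_main}.

\begin{rmk}\label{rmk_limits}
Proposition \ref{prop_log} holds for negative coefficients too. It therefore applies to the crepant boundary on any simultaneous log resolution of a klt family. But a divisor of positive discrepancy has negative weight, and Proposition \ref{prop_positive} no longer controls the sign of the sum. For a curve which is not complete, one would also have to control the contribution of the degenerate fibers. We leave both problems open.
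\end{rmk}

\end{document}
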